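\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\ff{\mathfrak{f}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}
\def\GL{\mathrm{GL}}
\def\Aut{\operatorname{Aut}}
\def\disc{\operatorname{disc}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\irr{\mathrm{irr}}
\def\red{\mathrm{red}}
\def\tW{\widetilde{W}}

\begin{document}

\title[The discriminant series of cubic fields]{The zeta integral of binary cubic forms and the continuation of the discriminant series of cubic fields}
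\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every number field, the Dirichlet series counting its cubic extensions by discriminant is continued to $\Re s>5/9$, with poles only at $1$ and $5/6$. Under the Lindel\"of hypothesis it is continued to $\Re s>1/2$. The main tool is a large sieve inequality for cubic fields. It comes from iterating the functional equation of the zeta integral that occurs in the trace formula for $G_2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Zeta integrals of prehomogeneous vector spaces enter the trace formula as carriers of arithmetic information. Finis, Hoffmann and Wakatsuki \cite{FHW} expressed the subregular unipotent term for $G_2$ through the zeta integral of binary cubic forms. The rational orbits fall into three classes \cite[Remark 2.3]{FHW}, and the irreducible ones correspond to cubic fields. However, the zeta integral sees a field $K$ only together with all its orders, which attaches the weight $\zeta_K(2s)$ to $K$. This paper is about removing that weight. Our main result (Theorem \ref{main}) continues the discriminant series of the fields themselves to $\Re s>5/9$, over any number field. Equivalently, the smoothed count of cubic extensions has error $O(X^{5/9+\eps})$.

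The theory of the zeta integral is due to Shintani \cite{Sh}, Wright \cite{Wr1}, and Datskovsky and Wright \cite{DW1}. The leading term of the count was found in \cite{DH} over $\Q$ and in \cite{DW2} in general. The term of order $X^{5/6}$ was established over $\Q$ in \cite{BST,TT}. The error exponent $2/3$ was reached over $\Q$ in \cite{BTT}, and for smoothed counts in \cite{SST}. The closest earlier work is that of Ahlquist \cite{Ah}, who relates the error to averages of Artin characters. Over $\Q$ he obtains an exponent below $2/3$ for the sharp count. Under the generalized Riemann hypothesis he obtains $2/3-1/51$ for the sharp count and $1/2$ for the smoothed one. For smoothed counts, we cover two thirds of the distance from $2/3$ to $1/2$ unconditionally. We also show that the Lindel\"of hypothesis suffices for $1/2$.

The new ingredient is a descent. Twisted by the Artin coefficient at $q$, the zeta function has a self-dual functional equation of conductor $q^2$. This combines Shintani's functional equation with a reflection of Ohno--Nakagawa type \cite{Oh,Na}, for which we use O'Dorney's method \cite{OD}. One application controls the mean square of a Dirichlet polynomial of length $N$ over discriminants up to $Y$ when $Y\ge N^3$. If the polynomial is a product, we discard a factor on the dual side and apply the functional equation again. For short factors this reaches $Y\ge N^{2+\eps}$ (Theorem \ref{sieve}).

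The recursion, and the use of an auxiliary prime, are modelled on Heath-Brown's quadratic large sieve \cite{HB2}; see also \cite{Li}. We also use Heath-Brown's identity \cite{HB1}, and the positivity of Rankin--Selberg coefficients as in \cite{TZ,LP}, which refines the large sieve of \cite{DK}.

\section{Main result}

Let $F$ be a number field. Fix a finite set $S$ of places containing the infinite places, those above $2$ and $3$, and those ramified over $\Q$. Let $\cO$ be the ring of $S$-integers, $\zeta^S$ its zeta function, and $F_S=\prod_{v\in S}F_v$. Ideals are non-zero ideals of $\cO$ unless we say otherwise, and $p$ denotes a prime ideal. We write $|n|$, $\mu(n)$ and $\omega(n)$ for the norm, the M\"obius function and the number of prime divisors. Note that $|p|\ge5$.

Let $\cA$ be the finite set of isomorphism classes of \'etale cubic $F_S$-algebras. For an \'etale cubic $F$-algebra $K$, put $K_S=K\otimes F_S$, and let $D_K$ be the norm of the discriminant of its maximal $\cO$-order. When $K_S$ is fixed, the norm of the relative discriminant of $K/F$ is a constant multiple of $D_K$. Put $L(s,K)=\zeta_K(s)/\zeta_F(s)$ and
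\[
\lambda_K(p)=\#\{\text{primes of $K$ of degree one over $p$}\}-1 ,
\]
and extend $\lambda_K$ to a completely multiplicative function.

Outside Section \ref{forms}, $K$ runs over isomorphism classes of cubic \emph{field} extensions of $F$. There are $O(Y)$ of them with $D_K\le Y$ \cite{DW2}. For $a\in\cA$ we set
\[
\Phi_a(s)=\sum_{K_S\cong a}D_K^{-s}.
\]
We write $\tW(s)=\int_0^\infty W(y)y^{s-1}dy$. The number $\eps>0$ is arbitrarily small and may change from line to line. Implied constants may depend on $F$, $S$, $\eps$ and on all data declared to be fixed.

\begin{thm}\label{main}
The series $\Phi_a(s)$ continues meromorphically to $\Re s>5/9$. It is holomorphic there apart from at most simple poles at $1$ and $5/6$, and it has polynomial growth in closed vertical strips. If $r_a$ and $r_a'$ are the residues, then for fixed $W\in C_c^\infty(\R_{>0})$ and $X\ge1$,
\[
\sum_{K_S\cong a}W(D_K/X)=r_a\tW(1)X+r_a'\tW(5/6)X^{5/6}+O(X^{5/9+\eps}).
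\]
\end{thm}

\begin{thm}\label{lind}
Assume the Lindel\"of hypothesis $L(\frac12+it,K)\ll (D_K(2+|t|))^\eps$ for the cubic extensions of $F$. Then Theorem \ref{main} holds with $1/2$ in place of $5/9$.
\end{thm}

Both theorems rest on the following unconditional inequality.

\begin{thm}\label{sieve}
Fix $k\ge1$. For $1\le i\le k$, let $\alpha_i$ be a function with $|\alpha_i|\le1$, supported on squarefree ideals of norm at most $N_i$, where $N_i\ge1$. Put $N=N_1\cdots N_k$ and $\Delta=\max N_i$. Then, for $Y\ge1$,
\[
\sum_{D_K\le Y}\ \prod_{i=1}^k\Big|\sum_n\alpha_i(n)\lambda_K(n)\Big|^2\ll (NY)^\eps\big(Y+(\Delta Y)^{1/2}N\big)N .
\]
\end{thm}

The right side has the size of the diagonal terms as soon as $Y\ge\Delta N^2$.

\begin{rem}
Since $S$ may be enlarged, any finite set of local conditions is allowed. For $F=\Q$ the residues are known (see \cite{BTT}), and we obtain
\begin{multline*}
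\sum_{\pm\disc K>0}W\Big(\frac{|\disc K|}{X}\Big)=\frac{A^\pm}{12\zeta(3)}\tW(1)X\\
+\frac{2B^\pm\zeta(1/3)}{3\Gamma(2/3)^3\zeta(5/3)}\tW(5/6)X^{5/6}+O(X^{5/9+\eps}),
\end{multline*}
where $A^+=B^+=1$, $A^-=3$ and $B^-=\sqrt3$.
\end{rem}

\begin{rem}\label{cyclic}
The discriminant series of the cyclic cubic extensions converges for $\Re s>1/2$ and has a pole at $1/2$ \cite{Wr2}. Hence both theorems hold with or without these fields, and $1/2$ cannot be lowered for both counts. We do not reach $1/2$ unconditionally; the loss occurs only in Lemma \ref{large}. We do not treat sharp cutoffs.
\end{rem}

\section{Cubic orders and the space of binary cubic forms}\label{forms}

This section assembles known ingredients into a summation formula. Here $K$ may be any \'etale cubic algebra, and $w_K=1/|\Aut_F K|$.

\subsection{Orders}
Let $V$ be the space of binary cubic forms, with the action $f\cdot g=\det(g)f((u,v)g^{-1})$ of $G=\GL(2)$. Over a field or a local ring, its orbits correspond to cubic algebras \cite{GGS}. For an $\cO$-order $R\subset K$, let $m_R$ be its index ideal in the maximal order, and put $D_R=D_K|m_R|^2$. Orders are counted as subrings of $K$.

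If $f$ is the form of $R\otimes\cO_p$, put
\[
\lambda_R(p)=\lambda(f)=\#\{\text{zeros of $f$ in }\mathbb{P}^1(\cO/p)\}-1,
\]
and extend $\lambda_R$ multiplicatively. We have $\lambda_R(p)=\lambda_K(p)$ for $p\nmid m_R$. Let $c_R$ be the product of the primes at which $f\equiv0$. Then $\lambda_R(p)=|p|$ for $p\mid c_R$, and $|\lambda_R(p)|\le2$ otherwise.

For squarefree $c$, the map $R\mapsto\cO+cR$ is a bijection onto the orders $R'$ with $c\mid c_{R'}$. It multiplies the index by $c^2$ and preserves $\lambda_R(p)$ for $p\nmid c$. By \cite{DW1},
\begin{equation}\label{DW}
\sum_{R\subset K}|m_R|^{-s}=\zeta^S(2s)\,\zeta^S(3s-1)\,\zeta_K^S(s)/\zeta_K^S(2s).
\end{equation}
Let $o(m)$ be the coefficients of $\zeta^S(s)^3\zeta^S(2s)\zeta^S(3s-1)$, extended by zero to non-integral ideals. It follows that
\begin{equation}\label{orders}
\#\{R\subset K: m_R=m,\ c\mid c_R\}\le o(m/c^2),\qquad \sum_m o(m)|m|^{-1-\eps}<\infty .
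\end{equation}

Fix $p$, and put $x=|p|^{-s}$ and $C=(1-x^2)^{-1}(1-|p|x^6)^{-1}$. Let $\nu\in\{0,1,2\}$ be the valuation of the discriminant of $K_p$. Let $\one_j$ be the indicator of $\nu=j$, and put $\ell=\lambda_K(p)\one_0$. Let $\tau$ be the indicator of the integral forms that reduce to a scalar multiple, possibly zero, of the cube of a linear form. We denote by $z$, $z^\lambda$ and $z^\tau$ the sums of $|\disc R|_p^s$ over the orders of $K_p$, weighted by $1$, $\lambda$ and $\tau$.

\begin{lem}\label{local}
We have
\begin{equation}\label{sieveid}
z-x^2z^\lambda=x^\nu/(1-x^2),
\end{equation}
and
\begin{align*}
z&=C\big[(1+x^4)\one_0+x(1+x^2)\one_1+x^2\ell+x^2\one_2\big],\\
z^\lambda&=C\big[(x^2+|p|x^4)\one_0+x(1+|p|x^4)\one_1+\ell+|p|x^6\one_2\big],\\
z^\tau&=Cx^2\big[(x^2+|p|x^4)\one_0+x(1+|p|x^4)\one_1+\one_2+|p|x^6\ell\big].
\end{align*}
\end{lem}

\begin{proof}
The formula for $z$ is the local form of \eqref{DW}. Identity \eqref{sieveid} is the discriminant-reducing identity of \cite{BST,BTT}, whose proof we recall. Let $\pi$ be a uniformizer. The suborders of index $p$ of an order correspond to the zeros of its form modulo $p$. A non-maximal order with primitive form has exactly one overorder of index $p$. The overorders of index $p$ of an order with form $\pi f$ correspond to the zeros of $f$. Counting inclusions of index $p$ in two ways gives
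\[
x^2(z^\lambda+z)=(z-x^\nu-x^4z)+x^4(z^\lambda+z).
\]
This is \eqref{sieveid}, and it determines $z^\lambda$.

On forms with non-unit discriminant one has $\tau=1-\lambda+|p|\one_{f\equiv0}$. Hence $z^\tau=(z-\one_0)-(z^\lambda-\ell)+|p|x^4z$, which is the last formula.
\end{proof}

\subsection{The functional equation}
Let $\A$ be the adele ring of $F$. For a Schwartz--Bruhat function $\varphi$ on $V(\A)$, put
\[
Z(\varphi,s)=\int_{G(F)\backslash G(\A)}|\det g|^{-2s}\sum_{f\in V(F),\ \disc f\ne0}\varphi(f\cdot g)\,dg .
\]
The variable in \cite{FHW} is our $2s$. We define $\hat\varphi$ by the standard additive character and the pairing $f_1f_4'-\frac13f_2f_3'+\frac13f_3f_2'-f_4f_1'$. We use the following facts from \cite{Sh,Wr1,DW1}; see also \cite[(3.1)]{FHW}.

The integral converges for $\Re s>1$, is meromorphic on $\C$, and satisfies $Z(\varphi,s)=Z(\hat\varphi,1-s)$. It has at most simple poles at $0,\frac16,\frac56,1$, and away from them it is bounded in vertical strips. Averaging $\varphi$ over the standard maximal compact subgroup does not change $Z$. After this averaging, the residue at $5/6$ is a constant times the continued Tate integral $\int_{\A^\times}|y|^{w}\hat\varphi(0,0,0,y)\,d^\times y$ at $w=2/3$.

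For factorizable $\varphi$ and product measures,
\[
Z(\varphi,s)=\sum_Kw_K\prod_vZ_v(\varphi_v,K_v,s),\qquad Z_v=\int_{G(F_v)}|\disc(f_K\cdot g)|_v^s\,\varphi_v(f_K\cdot g)\,dg,
\]
where $f_K$ is a form of $K$. The local integrals converge absolutely for $\Re s>1/6$. We give $G(\cO_p)$ volume one. If $\varphi_p$ is $G(\cO_p)$-invariant and supported on $V(\cO_p)$, then $Z_p$ is the sum of $\varphi_p(R)|\disc R|_p^s$ over the orders of $K_p$.

Applying the Euler operator to $\varphi$ at an infinite place multiplies these integrals by a constant times $s$. So $Z$ and $Z_S=\prod_{v\in S}Z_v$ decay rapidly in vertical strips.

For squarefree $q$ and $a\in\cA$, define
\[
\xi_a(s,q)=\sum_{K_S\cong a}w_K\sum_{R\subset K}\lambda_R(q)D_R^{-s}=\xi_a^{\irr}(s,q)+\xi_a^{\red}(s,q),
\]
where $\xi_a^{\irr}$ is the contribution of the fields.

\begin{lem}\label{fe}
Fix $a\in\cA$ and $W\in C_c^\infty(\R_{>0})$. There are functions $U_b$ $(b\in\cA)$, holomorphic for $\Re s>1/6$ and rapidly decaying in vertical strips, such that for all squarefree $q$,
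\[
\tW(1-s)\,\xi_a(1-s,q)=|q|^{2s-1}\sum_bU_b(s)\,\xi_b(s,q).
\]
Moreover, the residue of $\xi_a(s,q)$ at $5/6$ is $c_a'|q|^{-1/3}$, with $c_a'$ independent of $q$.
\end{lem}

\begin{proof}
Choose $\varphi_S$ smooth and compactly supported in the orbit of $a$, with $Z_S(\varphi_S,a,s)=\tW(s)$. Such a function is obtained by multiplying a sufficiently wide bump function by a function of $|\disc f|_S$. For $p\notin S$, let $\varphi_p$ be supported on $V(\cO_p)$, equal there to $\lambda$ if $p\mid q$ and to $1$ otherwise. Then $Z(\varphi,s)=\tW(s)\xi_a(s,q)$. As $W$ is arbitrary, $\xi_a$ is meromorphic, with at most the four simple poles above.

Modulo $p$, the function $\lambda+1$ is the sum of the indicators of $|p|+1$ hyperplanes. Their annihilators are the lines spanned by cubes of linear forms. Hence $\hat\varphi_p(f)=|p|^{-1}\tau(\pi f)$ for $p\mid q$ (cf.\ \cite{SST}). This multiplies the Tate integral by $|p|^{w-1}$, which gives the residue. It also gives $Z_p(\hat\varphi_p,K_p,s)=|p|^{2s-1}x^{-2}z^\tau$.

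We now use the Poisson formula furnished by Poitou--Tate duality \cite{OD}. Let $M$ be a finite Galois module with Cartier dual $M'$. For a function $\phi_v$ on $H^1(F_v,M)$, put
\[
\phi_v^*(y')=|H^0(F_v,M)|^{-1}\sum_y\phi_v(y)\langle y,y'\rangle ,
\]
using the Tate pairing. If almost every $\phi_v$ is the indicator of the unramified classes, then
\begin{equation}\label{poisson}
\frac1{|H^0(F,M)|}\sum_{y\in H^1(F,M)}\prod_v\phi_v(y)=\frac1{|H^0(F,M')|}\sum_{y'\in H^1(F,M')}\prod_v\phi_v^*(y').
\end{equation}

Let $M_\delta$ be $\Z/3\Z$ twisted by the quadratic character of $\delta\in F^\times/F^{\times2}$. Its dual is $M_{-3\delta}$. Globally and locally, the cubic algebras of discriminant class $\delta$ correspond to $H^1(M_\delta)/\pm1$. Counting them with weight $w_K$ amounts to counting cohomology classes with weight $1/(2|H^0(F,M_\delta)|)$.

Let $p\notin S$. If $\delta$ has odd valuation at $p$, the local cohomology vanishes, so $\one_1^*=\one_1$. Otherwise $\one_0$ is the indicator of the unramified classes, so $\one_0^*=\one_0$. Further, $\one_0+\ell$ is then $|H^0(F_p,M_\delta)|$ times the indicator of $0$, so its transform is $\one_0+\one_2$. Thus $\ell^*=\one_2$, and $\one_2^*=\ell$ by Fourier inversion. Lemma \ref{local} now gives
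\[
z^*=z,\qquad (x^{-2}z^\tau)^*=z^\lambda .
\]
At the places in $S$, the transform is a fixed linear operator on functions on $\cA$. Let $(U_b(s))_b$ be the image of $Z_S(\hat\varphi_S,\cdot\,,s)$ under it.

For $\Re s>1$, expand $Z(\hat\varphi,s)$ in the variables $|p|^{-s}$. Apply \eqref{poisson} to the coefficient of each monomial, and sum over $\delta$. We obtain $Z(\hat\varphi,s)=|q|^{2s-1}\sum_bU_b(s)\xi_b(s,q)$, and the lemma follows.
\end{proof}

\begin{lem}\label{reducible}
The function $\xi_a^{\red}(s,q)$ is holomorphic for $\Re s>1/2$ apart from at most a simple pole at $1$. For some $J$, and for $\Re s\ge\frac12+\eps$ and $|s-1|\ge\frac1{10}$,
\[
\sum_{|q|\le Q}\mu^2(q)\,|\xi_a^{\red}(s,q)|\ll Q^{1+\eps}(2+|\Im s|)^J .
\]
The residue of $\xi_a^{\irr}(s,q)$ at $1$ is $c_a|q|^{-1}$, with $c_a$ independent of $q$.
\end{lem}

\begin{proof}
The term $K=F^3$ is an Euler product which converges absolutely for $\Re s>1/2$ and is $O(|q|^\eps)$. Up to a multiple of this term, $\xi_a^{\red}$ is a sum over $\delta\in H^1(F,\Z/2\Z)$ with weight $1/2$, where $K=F\times F[t]/(t^2-\delta)$.

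On these algebras $\one_2=0$ and $\ell=\one_0+\chi$. Here $\chi$ is $1$, $-1$ or $0$ according as $p$ is split, inert or ramified in the quadratic factor. For $M=\Z/2\Z$, the transform fixes $\one_0$ and exchanges $\chi$ with $\one_1$. The transforms of $z/C$ and $z^\lambda/C$ are therefore
\begin{gather*}
(1+x^2+x^4)\one_0+x(1+x^2)\chi+x^2\one_1,\\
(1+x^2+|p|x^4)\one_0+x(1+|p|x^4)\chi+\one_1 .
\end{gather*}
So \eqref{poisson} turns the sum into $\sum_\psi L(s,\psi)E(s,\psi,q)$, taken over the Hecke characters with $\psi^2=1$. The factor $E$ is holomorphic for $\Re s>1/2$. If $\ff$ is the part of the conductor of $\psi$ outside $S$, then
\[
E(s,\psi,q)\ll|q\ff|^{\eps'}\,|\ff/(\ff,q)|^{-2\Re s}
\]
for every $\eps'>0$ in the stated range.

The quadratic large sieve \cite{HB2}, \cite[Theorem 1.1]{GL} and the approximate functional equation give $\sum_{|\ff|\le Z}|L(s,\psi)|^2\ll Z^{1+\eps'}(2+|\Im s|)^J$ in this range. A given divisor $\ff_1$ of $\ff$ divides $O(Q/|\ff_1|)$ of the ideals $q$. The continuation and the bound follow.

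By \cite{DW2} (see also \cite{BSW}), the number of fields with $K_S\cong a$ and $D_K\le X$ is asymptotic to a multiple of $X$. Their completions at finitely many primes are asymptotically independent, with probabilities proportional to $|p|^{-\nu}/|\Aut K_p|$. The product $\prod_p x^{-\nu}z$ converges uniformly in $K$ and $s\ge1$. Hence the residue of $\xi_a^{\irr}$ at $1$ is a product of local means.

Summed with weight $1/|\Aut K_p|$, each $\one_j$ gives $1$, and $\ell$ gives $0$. At $x=|p|^{-1}$, the functions $z$ and $z^\lambda$ thus give $C(1+x+\dots+x^4)$ and $C(x+x^2+\dots+x^5)$. The ratio is $|p|^{-1}$.
\end{proof}

\subsection{The summation formula}
From now on $R$ runs over the orders in cubic fields, and $w_R=w_K$. Put
\[
\cS_a(q,Y,W)=\sum_{K_S\cong a}\ \sum_{R\subset K}w_R\,\lambda_R(q)\,W(D_R/Y),\qquad W_b(y)=\frac1{2\pi i}\int_{(\sigma)}U_b(s)y^{-s}ds .
\]
For any fixed $\sigma>1/2$ and $j\ge0$ we have $y^jW_b^{(j)}(y)\ll y^{-\sigma}$.

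\begin{lem}\label{summation}
For squarefree $q$ and $Y\ge1/2$,
\begin{multline*}
\cS_a(q,Y,W)=c_a\tW(1)\frac{Y}{|q|}+c_a'\tW(5/6)\frac{Y^{5/6}}{|q|^{1/3}}+\frac Y{|q|}\sum_b\cS_b\Big(q,\frac{|q|^2}Y,W_b\Big)\\
+O\big(1+Y^{1/6}|q|^{1/3}+Y^{1/2+\eps}\cE(q)\big),
\end{multline*}
where $\cE(q)\ge0$ is independent of $Y$ and $\sum_{|q|\le Q}\cE(q)\ll Q^{1+\eps}$.
\end{lem}

\begin{proof}
Start from $\frac1{2\pi i}\int_{(2)}\tW(s)\xi_a^{\irr}(s,q)Y^sds$, and move the contour to $\Re s=\frac12+\eps$. The residues are the first two terms. Replace $\xi_a^{\irr}$ by $\xi_a$, move to $\Re s=\frac12-\eps$, and apply Lemma \ref{fe}. The integral becomes
\[
\frac Y{|q|}\cdot\frac1{2\pi i}\int_{(1/2+\eps)}\sum_bU_b(s)\,\xi_b(s,q)\Big(\frac{|q|^2}Y\Big)^sds .
\]
Replace $\xi_b$ by $\xi_b^{\irr}$ and move to $\Re s=2$. This gives the third term, together with residues of size $O(1)$ and $O(Y^{1/6}|q|^{1/3})$. By Lemma \ref{reducible}, the two replacements cost $O(Y^{1/2+\eps}\cE(q))$.
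\end{proof}

\section{Proof of the main result}

We deduce Theorems \ref{main} and \ref{lind} from Theorem \ref{sieve} and the next two lemmas. These three statements are proved in Section \ref{mean}.

\begin{lem}\label{halasz}
Fix $k\ge1$ and $\gamma>0$. Let $\alpha$ be bounded and supported on squarefree ideals of norm at most $N$. If $B^k\gg Y^2(NY)^\gamma$, then
\[
\#\Big\{K: D_K\le Y,\ \Big|\sum_n\alpha(n)\lambda_K(n)\Big|^2\ge NB\Big\}\ll(NY)^\eps(N/B)^k .
\]
\end{lem}

\begin{lem}\label{second}
For each $\eps>0$ there is a $J$ such that, for fixed $\sigma\in(\frac12,1)$,
\[
\sum_{D_K\le Y}|L(\sigma+it,K)|^2\ll Y^{1+\eps}(2+|t|)^J .
\]
\end{lem}

We first compare $L(s,K)$ with smooth sums. Fix $h\in C_c^\infty((\frac18,1))$ equal to $1$ on $[\frac14,\frac34]$, and put
\[
B_K(N,t)=\sum_n\mu^2(n)\lambda_K(n)h(|n|/N)|n|^{-it}.
\]
Since $2<|p|^{1/2}$, we have $L(s,K)=E_K(s)\sum_n\mu^2(n)\lambda_K(n)|n|^{-s}$, where the Dirichlet series $E_K^{\pm1}$ converge absolutely for $\Re s>1/2$, uniformly in $K$. For $u$ in a fixed vertical strip and any fixed $J$, Mellin inversion gives
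\begin{multline}\label{BtoL}
\sum_{(n,m)=1}\mu^2(n)\lambda_K(n)\,h\Big(\frac{|n|}N\Big)\Big(\frac{|n|}N\Big)^u|n|^{-it}\\
\ll|m|^\eps N^{1/2+\eps}\int_\R\frac{|L(\frac12+\eps+iy,K)|\,dy}{(1+|y-t+\Im u|)^J}.
\end{multline}

Conversely, fix $\sigma\in(\frac12,1)$, and put $Y_t=Y(2+|t|)^{2[F:\Q]}$. For $D_K\le Y$,
\begin{equation}\label{LtoB}
L(\sigma+it,K)\ll Y_t^\eps\Big(1+\sum_NN^{-\sigma}\int_\R\frac{|B_K(N,y)|\,dy}{(1+|y-t|)^J}\Big),
\end{equation}
where $N$ runs over the powers of $2$ with $N^2\ll Y_t^{1+\eps}$. To see this, use the approximate functional equation \cite[Theorem 5.3 and Proposition 5.4]{IK}, with analytic conductor $\mathfrak q\ll Y_t$. A dyadic piece of length $N$ has weight $N^{-\sigma}$ in the first sum. In the second it has weight $\mathfrak q^{1/2-\sigma}N^{\sigma-1}$, which is $\ll Y_t^\eps N^{-\sigma}$ in the relevant range $N\le\mathfrak q^{1/2}Y_t^\eps$. Now sum the coefficients of $E_K$ absolutely, and write each smooth weight as $h$ times its Mellin integral. Note that $|B_K(N,-y)|=|B_K(N,y)|$.

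\subsection{Large values}
Put $\kappa=5/3$, or $\kappa=3/2$ if the Lindel\"of hypothesis is assumed. Fix a small $\delta>0$ with $1/(2\delta)\in\Z$, and then a sufficiently small $\eta>0$. Let $X$ be large, and put
\[
M_K(s)=\sum_{|n|\le X^\delta}\mu(n)\lambda_K(n)|n|^{-s}.
\]
We call $K$ \emph{exceptional at $\sigma$} if
\[
\max_{|t|\le X^\eta}\big(|L(\sigma+it,K)|+|M_K(\sigma+it)|\big)>X^{\delta^2}.
\]

\begin{lem}\label{large}
Fix $\sigma\in(\frac12,1)$. For $1\le Y\le X$, the number of fields with $D_K\le Y$ that are exceptional at $\sigma$ is $O(X^{3\delta}Y^{\kappa-\sigma})$.
\end{lem}

\begin{proof}
Let $K$ be exceptional. By \eqref{LtoB} and a dyadic subdivision, there are a power of two $N\le X$ and a real $t$ with $|t|\le2X^\eta$ such that one of
\[
B_K(N,t),\qquad \sum_{N/2<|n|\le\min(N,X^\delta)}\mu(n)(N/|n|)^\sigma\lambda_K(n)|n|^{-it}
\]
has modulus at least $N^\sigma X^{\delta^2/2}$. Under the Lindel\"of hypothesis we may assume that it is the second. In either case $N\gg X^{\delta^2/2}$, so the integers $k$ chosen below are bounded in terms of $\delta$. Let $\cN$ be the number of fields belonging to a given $N$ and a given one of the two sums. Put $v=2\sigma-1$.

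Let $t_0$ be the integer nearest to $t$, and expand $(|n|/N)^{-i(t-t_0)}$ in powers of $t-t_0$. The terms of degree above $\log X$ are negligible. Hence one of $O(X^\eta\log X)$ Dirichlet polynomials, with bounded coefficients independent of $K$, is $\gg N^\sigma$ at $K$. Theorem \ref{sieve} and Lemma \ref{halasz} give
\begin{align}
\cN&\ll X^\delta\,(Y+Y^{1/2}N^{k+1/2})\,N^{-kv},\label{i}\\
\cN&\ll X^\delta N^{k(1-v)}\qquad\text{if $N\le Y$ and $N^{kv}\ge Y^{25/12}$}.\label{ii}
\end{align}
For the sum $B_K$, since $\eta$ is small, \eqref{BtoL} and Lemma \ref{second} give in addition
\begin{equation}\label{iii}
\cN\ll X^\delta\,YN^{-v}.
\end{equation}

For the second sum we have $N\le2X^\delta$. Use \eqref{i} with the largest $k$ such that $N^{2k+1}\le Y$, or the trivial bound $\cN\ll Y$ if $Y<N^3$. This gives $\cN\ll X^\delta N^{3/2}Y^{1-v/2}$, and $1-v/2=3/2-\sigma$. The lemma follows for $\kappa=3/2$.

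For the first sum we may assume $Y\ge2$, and we write $N=Y^\theta$. We must show that one of the three bounds has exponent of $Y$ at most $5/3-\sigma=7/6-v/2$. There are four cases.

(a) If $\theta\ge1/3$, then \eqref{iii} has exponent at most $1-v/3$, which suffices.

(b) If $\theta<1/3$ and $v\ge5/6$, choose $k$ with $5/2\le k\theta\le3$. Then \eqref{ii} applies, with exponent at most $3(1-v)\le1/2$.

(c) If $\theta\le4/15$, take the least $k$ with $k\theta\ge1/3$. Then $(k+\frac12)\theta\le2/3$. The exponent in \eqref{i} is affine in $v$. It is at most $7/6$ at $v=0$, and it equals $\max(1-k\theta,\frac12+\frac\theta2)\le2/3$ at $v=1$.

(d) Let $4/15<\theta<1/3$ and $v<5/6$. Use \eqref{iii} if $\theta\ge1/(5-2v)$, and \eqref{i} with $k=2$ otherwise. In both cases the exponent is at most $1-v/(5-2v)$. The required inequality is equivalent to $(5-6v)(1-v)\ge0$.
\end{proof}

\begin{lem}\label{moebius}
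Let $1\le Q\le X$ and $1\le Y\le\min(X,QX^\delta)$. For each order $R$, let $h_R$ be a smooth function supported in $[\frac14,1]$, each of whose derivatives is bounded uniformly in $R$. Then
\[
\sum_{D_R\le Y}D_R^{-1/2}\Big|\sum_q\mu(q)\lambda_R(q)h_R(|q|/Q)\Big|\ll X^{O(\delta)}\,Q\,Y^{\kappa-3/2},
\]
where the constant in the exponent is absolute.
\end{lem}

\begin{proof}
The series $L^*(s)=\sum_n\lambda_K(n)|n|^{-s}$ is $L(s,K)$ times a holomorphic function which is uniformly bounded for $\Re s\ge\frac12+\delta$. We have $\sum_q\mu(q)\lambda_R(q)|q|^{-s}=E_R(s)/L^*(s)$, where
\[
E_R(s)=\prod_{p\mid m_R}\frac{1-\lambda_R(p)|p|^{-s}}{1-\lambda_K(p)|p|^{-s}}\ll|m_R|^\eps|c_R|^{1/2}\qquad(\Re s\ge\tfrac12).
\]
The coefficients of $(1-M_KL^*)^{1/\delta}$ vanish at all norms up to $X$. As in \cite{HB1}, the sum over $q$ therefore equals
\[
\frac1{2\pi i}\int_{(\sigma)}E_R(s)M_K(s)\sum_{0\le j<1/\delta}\big(1-M_K(s)L^*(s)\big)^j\,\widetilde h_R(s)Q^sds
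\]
for any $\sigma>1/2$. The range $|\Im s|>X^\eta$ is negligible, by convexity and the decay of $\widetilde h_R$. If $K$ is not exceptional at $\sigma$, the integral is $\ll X^{3\delta}|c_R|^{1/2}Q^\sigma$. With $\sigma=1$, this bound holds trivially for every $K$.

Let $\sigma_K$ be the least of the numbers $\frac12+\delta,\frac12+2\delta,\dots,1-\delta$ at which $K$ is not exceptional, or $1$ if there is none. By \eqref{orders}, $\sum_{R\subset K,\,D_R\le Y}|c_R|^{1/2}|m_R|^{-1}\ll X^\eps$. So the left side of the lemma is $\ll X^{4\delta}\sum_{D_K\le Y}D_K^{-1/2}Q^{\sigma_K}$.

For $Z\le Y$, the number of $K$ with $D_K\le Z$ and $\sigma_K=\sigma$ is $\ll X^{4\delta}Z^{\kappa-\sigma}$. This is trivial for $\sigma=\frac12+\delta$, and otherwise it is Lemma \ref{large} at $\sigma-\delta$. By partial summation, the total is at most $X^{O(\delta)}$ times
\[
\max_{1/2\le\sigma\le1}Y^{\kappa-1/2-\sigma}Q^\sigma\le X^\delta QY^{\kappa-3/2}.\qedhere
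\]
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{lind}}
By \eqref{sieveid}, for large $\Re s$ we have
\[
\Psi(s):=\zeta^S(2s)\sum_{K_S\cong a}w_KD_K^{-s}=\sum_q\mu(q)|q|^{-2s}\,\xi_a^{\irr}(s,q).
\]
The smoothed sum of the coefficients of $\Psi$ is therefore
\[
I_W(X)=\sum_q\mu(q)\,\cS_a(q,X/|q|^2,W).
\]
Insert a partition of unity $\sum_Qh_0(|q|/Q)=1$, where $Q$ runs over the powers of $2$ and $h_0$ is smooth and supported in $[\frac14,\frac34]$. Only $Q\ll X^{1/2}$ contributes.

Let $Q>X^{1/3}$. Then $D_R\asymp Y:=X/Q^2\le X^{1/3}<Q$. By Lemma \ref{moebius}, this $Q$ contributes
\[
\ll X^{O(\delta)}\,Y^{1/2}\,Q\,Y^{\kappa-3/2}\le X^{\kappa/3+O(\delta)}.
\]

For $Q\le X^{1/3}$ we apply Lemma \ref{summation}. Its error terms add up to $O(X^{1/2+\eps})$. In the two polar terms we complete the sums over $q$, at a cost of $O(X^{1/2})$. The remaining terms are
\[
\sum_b\sum_{K_S\cong b}\ \sum_{R\subset K}w_R\sum_q\mu(q)\lambda_R(q)\,h_0\Big(\frac{|q|}Q\Big)\frac X{|q|^3}\,W_b\Big(\frac{D_RX}{|q|^4}\Big).
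\]
Put $Y=Q^4/X$, so that $Y\le Q\le X^{1/3}$. The orders with $D_R>YX^\delta$ are negligible, by the decay of $W_b$. For the others, the bounds for $W_b$ with $\sigma=\frac12+\eps$ show that the weight has the form $X^{1/2+\eps}Q^{-1}D_R^{-1/2}h_R(|q|/Q)$. Lemma \ref{moebius} again gives $O(X^{\kappa/3+O(\delta)})$.

Since $\delta$ is arbitrarily small,
\[
I_W(X)=\frac{c_a}{\zeta^S(3)}\tW(1)X+\frac{c_a'}{\zeta^S(2)}\tW(5/6)X^{5/6}+O(X^{\kappa/3+\eps}).
\]
Now $I_W(X)$ vanishes for small $X$, and $\tW(s)\Psi(s)=\int_0^\infty I_W(X)X^{-s-1}dX$. So $\Psi$ continues to $\Re s>\kappa/3$, with at most simple poles at $1$ and $5/6$.

By the uniform boundedness principle, the implied constant is bounded by a fixed $C^j$-norm of $W$ when $W$ is supported in $[1,2]$. Taking $W(y)=W_0(y)y^{-s}$ with $\tW_0(0)=1$ shows that $\Psi$ has polynomial growth.

Finally, $1/\zeta^S(2s)$ converges absolutely for $\Re s>1/2$, and $w_K=1$ unless $K$ is cyclic. By Remark \ref{cyclic}, $\Phi_a$ has the same analytic properties as $\Psi$. Mellin inversion gives the asymptotic formula. \qed

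\section{Proofs of the mean value estimates}\label{mean}

\subsection{Proof of Lemma \ref{halasz}}
Let $\cK$ be the set to be counted. Let $\rho_K$ be the two-dimensional Artin representation of $K$, and $\chi_K$ its character. Let $b_{K,K'}(n)$ be the coefficients of $L(s,\rho_K\otimes\rho_{K'})$, indexed by all integral ideals of $F$.

The coefficient of the logarithm of this series at $p^j$ is $1/j$ times the mean of $\chi_K\chi_{K'}$ over the coset $\mathrm{Frob}_p^jI_p$ of the inertia group. It is therefore a positive semi-definite matrix in $K,K'\in\cK$. For $j=1$ it remains so after subtracting $\lambda_K(p)\lambda_{K'}(p)$, because $\lambda_K(p)$ is the mean of $\chi_K$ over the same coset. Now exponentiate and use Schur's product theorem. Every matrix $(b_{K,K'}(n))$ is positive semi-definite, and for $n=\prod p^{j_p}$ prime to $S$ it dominates $(\lambda_K(n)\lambda_{K'}(n))/\prod j_p!$.

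If $K\not\cong K'$, then $\rho_K\otimes\rho_{K'}$ has no invariant vector. It factors through a subgroup of $S_3\times S_3$, and such a group is monomial. So its $L$-function is entire, and its conductor is $O(Y^4)$. Moving the contour to $\Re s=\eps$ and using convexity, we get
\[
\sum_nb_{K,K'}(n)\exp(-|n|/N^k)\ll(NY)^\eps Y^2 .
\]
For $K=K'$ this sum is $O(N^{k+\eps})$.

Let $n$ run over the ideals with $|n|\le N^k$ and all $j_p\le k$. Then $\prod j_p!\ll N^\eps$, and for any complex numbers $\beta_K$ we obtain
\[
\sum_n\Big|\sum_{K\in\cK}\beta_K\lambda_K(n)\Big|^2\ll(NY)^\eps\big(N^k+\#\cK\,Y^2\big)\sum_K|\beta_K|^2 .
\]
Apply the dual inequality to the $k$-th power of $\sum_n\alpha(n)\lambda_K(n)$. It gives $\#\cK\,B^k\ll(NY)^\eps(N^k+\#\cK\,Y^2)$. The last term can be absorbed when $NY$ is large, and otherwise the lemma is trivial. \qed

\subsection{The descent step}
Let $N\ge1$. Let $\alpha$ be supported on squarefree ideals with $N\ll|n|\le N$, and assume $\alpha(n)\ll N^\eps$. Put
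\[
A_K(d,m,u)=\sum_{(n,m)=1}\alpha(dn)\Big(\frac{|dn|}N\Big)^u\lambda_K(n),\qquad A_K=A_K(1,1,0).
\]

\begin{lem}\label{descent}
Let $Y_0\ge N^2$, $Y_1=N^4/Y_0$ and $H\ge0$. Suppose that for some fixed $J$,
\begin{equation}\label{hyp}
\sum_{D_K\le Z}D_K^{-1/2}|A_K(d,m,u)|^2\ll(NZ|m|)^\eps(1+|u|)^J\Big(1+\frac Z{Y_1}\Big)\frac H{|d|}
\end{equation}
for all $Z\ge1$, all $d$ and $m$, and $u$ in any fixed vertical strip. Then
\[
\sum_{D_K\le Y_0}D_K^{-1/2}|A_K|^2\ll Y_0^\eps\big(Y_0^{1/2}N+H\big).
\]
The implied constant depends only on $\eps$ and on the constants in the assumptions.
\end{lem}

\begin{proof}
We may assume that $Y_0$ is large and that $H\ge N^2$. Fix a small $\eps_0>0$. Choose a squarefree ideal $m_0$ such that
\begin{equation}\label{tail}
\sum_{e\ne1,\ (e,m_0)=1}\mu^2(e)\,8^{\omega(e)}|e|^{-1-\eps_0}\le\tfrac12 .
\end{equation}
The sum $A_K$ is a bounded linear combination of the sums attached to the functions $n\mapsto\alpha(gn)\one_{(n,m_0)=1}$ with $g\mid m_0$. These functions satisfy the same assumptions. So we may suppose that $\alpha$ is supported on ideals prime to $m_0$.

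\emph{Step 1: from fields to orders.} Put
\[
A_R(d,u)=\sum_n\alpha(dn)\Big(\frac{|dn|}N\Big)^u\lambda_R(n)=\sum_{g\mid m_R}\mu^2(g)\lambda_R(g)A_K(dg,m_R,u).
\]
For squarefree $g$, \eqref{orders} gives
\[
\sum_{R\subset K,\ m_R=m}\lambda_R(g)^2\le4^{\omega(g)}\sum_{c\mid g}|c|^2o(m/c^2).
\]
The right side does not depend on $K$. Its sum over $|m|\le Z$ with weight $|m|^{-1}$ is $O((|g|Z)^\eps)$. Apply Cauchy's inequality in $g$, then \eqref{hyp}, and then sum over $|g|\le N$. We find
\begin{equation}\label{hypR}
\sum_{D_R\le Z}D_R^{-1/2}|A_R(d,u)|^2\ll(NZ)^\eps(1+|u|)^J\Big(1+\frac Z{Y_1}\Big)\frac H{|d|}.
\end{equation}

Let $e$ be squarefree. The sum $A_R(de,u)$ involves only ideals $n$ prime to $e$. Write $R=\cO+cR'$ with $c=(e,c_R)$. For any function $\Theta\ge0$ we get
\begin{multline}\label{content}
\sum_Rw_R\Theta(D_R)\lambda_R(e)^2|A_R(de,u)|^2\\
\le4^{\omega(e)}\sum_{c\mid e}|c|^2\sum_Rw_R\Theta(|c|^4D_R)|A_R(de,u)|^2 .
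\end{multline}

\emph{Step 2: coprime pairs.} Fix $W\in C_c^\infty((0,2))$ with $W\ge0$, and $W\ge1$ on $[\frac18,1]$. Call $(d,Y)$ \emph{admissible} if $Y_0|d|^{-4}\le Y\le Y_0$. Put
\begin{align*}
\cM(d,Y)&=\sum_Rw_RW(D_R/Y)|A_R(d,0)|^2,\\
\cT(d,Y)&=\sum_{(n_1,n_2)=1}\alpha(dn_1)\overline{\alpha(dn_2)}\sum_a\cS_a(n_1n_2,Y,W).
\end{align*}
Both vanish unless $Y\ge1/2$ and $|d|\le N$. We claim that for admissible pairs,
\begin{equation}\label{Tbound}
\cT(d,Y)\ll Y_0^\eps\,(YN+Y^{1/2}H)/|d| .
\end{equation}

Put $N_d=N/|d|$, and apply Lemma \ref{summation} with $q=n_1n_2$, so that $|q|\asymp N_d^2$. The polar terms and the error terms contribute
\[
\ll Y_0^\eps\big(Y+Y^{5/6}N_d^{4/3}+Y^{1/6}N_d^{8/3}+Y^{1/2}N_d^2\big).
\]
The second term equals $(YN_d)^{2/3}(Y^{1/2}N_d^2)^{1/3}$. The third is at most $Y^{1/2}N^2/|d|$, since $Y\ge N^2|d|^{-4}$. So all four are acceptable.

In the dual term, insert the Mellin integral for $W_b$. Use the line $\sigma_R=\frac12+\eps$ if $D_R\le Y_1$, and the line $\sigma_R=\frac52$ otherwise. With $u=2s-1$, the integrand is
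\[
U_b(s)\,Y^{1-s}D_R^{-s}N_d^{4s-2}\,\Big(\frac{|dn_1|}N\Big)^u\Big(\frac{|dn_2|}N\Big)^u .
\]
Detect $(n_1,n_2)=1$ by M\"obius inversion, and note that $N_d^4/Y\le Y_1$. For each $a$ and $b$, the dual term is bounded by a constant times
\[
Y^{1/2}\sum_e\mu^2(e)\sum_R\frac{\lambda_R(e)^2}{D_R^{1/2}}\Big(\frac{Y_1}{D_R}\Big)^{\sigma_R-1/2}\int_{(\sigma_R)}\big|U_b(s)A_R(de,u)A_R(de,\bar u)\big|\,|ds| .
\]
Split the sum over $R$ dyadically. In each range use Cauchy's inequality, then \eqref{content} with $\Theta(D)=D^{-1/2}\one_{D\le Z}$, and then \eqref{hypR}. The result is $\ll Y_0^\eps Y^{1/2}\sum_{|e|\le N}H/|de|$. This proves \eqref{Tbound}.

\emph{Step 3: common factors.} By M\"obius inversion,
\[
\cT(d,Y)=\sum_e\mu(e)\sum_Rw_RW(D_R/Y)\lambda_R(e)^2|A_R(de,0)|^2 .
\]
The term $e=1$ is $\cM(d,Y)$. Hence \eqref{content} gives
\[
\cM(d,Y)\le|\cT(d,Y)|+\sum_{e\ne1,\ (e,m_0)=1}\mu^2(e)\,4^{\omega(e)}\sum_{c\mid e}|c|^2\cM(de,Y/|c|^4).
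\]
If $(d,Y)$ is admissible, so is $(de,Y/|c|^4)$. Let $\Lambda$ be the least number such that
\[
\cM(d,Y)\le\Lambda\,(YN+Y^{1/2}H)\,|d|^{-1-\eps_0}
\]
for all admissible pairs. It is finite. By \eqref{Tbound} and \eqref{tail}, $\Lambda\le O(Y_0^{\eps_0})+\Lambda/2$. Thus, for admissible pairs,
\begin{equation}\label{Mbound}
\cM(d,Y)\ll Y_0^{\eps_0}\,(YN+Y^{1/2}H)/|d| .
\end{equation}

\emph{Step 4: back to fields.} Let $1\le Y\le Y_0^{1-\eps_0}$, and consider the fields with $Y/2<D_K\le Y$. Put $P=(Y_0/Y)^{1/2}\ge Y_0^{\eps_0/2}$. Let $\cP$ be the set of primes with $P/2<|p|\le P$, so that $\#\cP\gg P/\log P$.

If more than nine tenths of $\cP$ is inert in $K$, then $|\sum_{p\in\cP}\lambda_K(p)|\ge\frac7{10}\#\cP$. Apply Lemma \ref{halasz} with $B\asymp P/\log^2P$ and with $k$ large in terms of $\eps_0$. There are $O(Y_0^\eps)$ such fields, and they contribute $O(Y_0^\eps N^2)$.

For any other $K$, at least a tenth of the primes $p\in\cP$ are not inert. For each of them $K$ has an order $R$ of index $p$. This order satisfies $Y_0/8<D_R\le Y_0$, $|\lambda_R(p)|\le2$ and
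\[
A_K=A_R(1,0)+(\lambda_K(p)-\lambda_R(p))A_K(p,1,0).
\]
Summing over these $K$ and $p$, we get
\[
\#\cP\sum_K|A_K|^2\ll\cM(1,Y_0)+\sum_{p\in\cP}\cM(p,Y).
\]
All the pairs on the right are admissible. By \eqref{Mbound},
\[
\sum_KD_K^{-1/2}|A_K|^2\ll Y_0^{2\eps_0}\,\frac{Y_0N+Y_0^{1/2}H}{PY^{1/2}}=Y_0^{2\eps_0}\big(Y_0^{1/2}N+H\big).
\]
Summing over dyadic $Y$ gives the required bound for $D_K\le Y_0^{1-\eps_0}$. The assumption \eqref{hyp} remains true when $Y_0$ is increased. So we may replace $Y_0$ by $Y_0^{1+2\eps_0}$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{sieve}}
Let $\alpha=\mu^2\cdot(\alpha_1*\dots*\alpha_k)$. We first show by induction on $k$ that
\begin{equation}\label{multi}
\sum_{D_K\le Y}D_K^{-1/2}\Big|\sum_n\alpha(n)\lambda_K(n)\Big|^2\ll(NY)^\eps\big(Y^{1/2}N+\Delta^{1/2}N^2\big).
\end{equation}
For $k=0$, with $N=\Delta=1$, this follows from the bound for the number of fields. Let $k\ge1$. By dyadic subdivision we may assume that $\alpha_i$ is supported on $N_i/2<|n|\le N_i$.

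Split $A_K(d,m,u)$ according to the $O(N^\eps)$ factorizations $d=d_1\cdots d_k$. Each part is a sum over $k$ variables of lengths $N_i/|d_i|$, whose product is squarefree and prime to $dm$. The factor $(|dn|/N)^u$ is a product of bounded functions of the single variables.

Let $\Delta'\le\Delta$ be the greatest of these lengths, and fix the corresponding variable. What remains is a sum of the same kind in $k-1$ variables. Its total length is $N_d/\Delta'$, where $N_d=N/|d|$, and each of its variables has length at most $\Delta'$. Minkowski's inequality and the induction hypothesis give
\begin{align*}
\sum_{D_K\le Z}D_K^{-1/2}|A_K(d,m,u)|^2&\ll(NZ)^\eps\max_{1\le\Delta'\le\Delta}\Delta'^2\Big(Z^{1/2}\frac{N_d}{\Delta'}+\Delta'^{1/2}\frac{N_d^2}{\Delta'^2}\Big)\\
&\le(NZ)^\eps\Big(1+\Big(\frac{Z\Delta}{N^2}\Big)^{1/2}\Big)\frac{\Delta^{1/2}N^2}{|d|}.
\end{align*}
Take $Y_0=\max(Y,\Delta N^2)$, so that $Y_1\le N^2/\Delta$. Then \eqref{hyp} holds with $H=\Delta^{1/2}N^2$, and Lemma \ref{descent} gives \eqref{multi}.

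Now expand the product of the $k$ polynomials in the theorem. Write $n_i=g_in_i'$, where $g_i$ collects the primes of $n_i$ that also divide another $n_j$. Then $g=g_1\cdots g_k$ is squarefull, $\lambda_K(g)\ll N^\eps$, and $n_1'\cdots n_k'$ is squarefree and prime to $g$.

For fixed $g_1,\dots,g_k$, the bound \eqref{multi} applies with $N/|g|$ in place of $N$. The sum of $|g|^{-1/2}$ over these tuples is $O(N^\eps)$. By Minkowski's inequality, \eqref{multi} holds for the product itself. Multiplying by $Y^{1/2}$ proves the theorem. \qed

\subsection{Proof of Lemma \ref{second}}
For $0<\beta\le1/2$, consider the following assertion: there is a $J$ such that, for every fixed $\sigma\in(\frac12,1)$,
\[
\sum_{D_K\le Y}|L(\sigma+it,K)|^2\ll Y^{1+\beta+\eps}(2+|t|)^J .
\]
It holds for $\beta=1/2$ by convexity. It is enough to show that it passes from $\beta$ to $\beta/2$.

Take $\alpha(n)=\mu^2(n)h(|n|/N)|n|^{-it}$, so that $A_K=B_K(N,t)$. By \eqref{BtoL} and the assertion for $\beta$,
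\[
\sum_{D_K\le Z}D_K^{-1/2}|A_K(d,m,u)|^2\ll(NZ|m|)^\eps(1+|u|)^J(2+|t|)^J\,Z^{1/2+\beta}\frac N{|d|}.
\]
So \eqref{hyp} holds with $H=(2+|t|)^JNY_1^{1/2+\beta}$.

Let $Y\ge N^2$ and $Y_0=Y^{1+\beta}$. Then $Y_1\le Y^{1-\beta}$, and $(1-\beta)(\frac12+\beta)\le\frac12(1+\beta)$. Lemma \ref{descent} yields
\[
\sum_{D_K\le Y}|B_K(N,t)|^2\ll N\,Y^{1+\beta/2+\eps}(2+|t|)^J\qquad(Y\ge N^2).
\]
Insert this into \eqref{LtoB}, with $Y$ replaced by a constant times $Y_t^{1+\eps}$. We obtain the assertion for $\beta/2$, with a larger $J$. \qed

\end{document}
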